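\documentclass[leqno]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,a4wide}
\def\R{\mathbb{R}}
\def\one{\mathbf{1}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Uniqueness of the positive solution for Hamiltonian elliptic systems,\\ fourth order Schr\"odinger equations and Choquard equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper concerns the Hamiltonian system $-\Delta u+u=v^q$, $-\Delta v+v=u^p$ in $\R^N$. For every $N\ge1$ and all $p,q>0$ with $pq>1$, we prove that it has at most one positive solution vanishing at infinity, up to translation. No assumption is made on the energy or on the Morse index. The logarithmic derivatives of a solution form a front of a monotone system, and we compare two such fronts by sliding with dilations. The same method gives uniqueness for the fourth order Schr\"odinger equation $(a-\Delta)(b-\Delta)u=u^p$, and for the Choquard equation when the exponent and the order of the Riesz potential are at least two.
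\end{abstract}

\section{Introduction}

We consider the simplest Hamiltonian system which extends the stationary nonlinear Schr\"odinger equation $-\Delta u+u=u^p$. Its positive solutions describe the spikes of singularly perturbed systems, and they include the extremal functions of second order Sobolev inequalities (see the survey of Bonheure, dos Santos and Tavares \cite{BDT}). Our aim is to show that the positive solution is unique, and then to treat two related equations in the same way.

For the scalar equation, uniqueness is a theorem of Kwong \cite{Kw}, which followed the works of Coffman \cite{Co} and of McLeod and Serrin \cite{MS}. For the system, existence was obtained in \cite{FY,Si,BDR}. Radial symmetry was proved in \cite{FY,BS} for $p,q>1$, and in \cite{BDR} for solutions of least energy. Without the linear terms, the system is scale invariant, and this gives uniqueness in a ball and in the critical case \cite{Da,HV}. With the linear terms, uniqueness is a long-standing question (see \cite{RT,BDT}). To our knowledge, it has remained open for general exponents even among solutions of least energy.

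Our strategy comes from the work of Forcadel, Ghorbel and Walha \cite{FGW} on the accelerated Frenkel-Kontorova model. That model has no apparent comparison principle. They take a combination of the unknown and of its derivative as a new unknown, which makes the system monotone. They then slide one front over another, using comparison principles on two half-lines and a strong maximum principle. Here the new unknowns are logarithmic derivatives, and dilations replace translations.

Several other ingredients are borrowed. The sliding method is due to Berestycki and Nirenberg \cite{BN}, and the integral form of the moving plane method to Chen, Li and Ou \cite{CLO}. The order that we use is the likelihood ratio order of total positivity \cite{Ka}. The combination of a single sign change with homogeneity and scaling appears, for linearized equations, in \cite{CGNT,FL}. Quotients of solutions and weighted Pohozaev functions are used for scalar equations in \cite{KT,SW}, and the Pohozaev identity for systems can be found in \cite{Mi}.

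\subsection{The Hamiltonian system}

The system is
\begin{equation}\label{sys}
\left\{\begin{array}{l}
-\Delta u+u=v^q\\
-\Delta v+v=u^p
\end{array}\right.\qquad\mbox{in }\R^N.
\end{equation}
For each equation of this paper, a \emph{positive solution} is a classical solution whose components are positive and tend to $0$ at infinity.

\paragraph{Assumption (A)} $N\ge1$, $p>0$, $q>0$ and $pq>1$.

\medskip
Let $r=|x|$ and $n=N-1$. For a radial positive solution, we set
\begin{equation}\label{unk}
A=-\frac{u'}{u},\qquad B=-\frac{v'}{v},\qquad \alpha=\frac{v^q}{u},\qquad \beta=\frac{u^p}{v}.
\end{equation}
Then \eqref{sys} becomes
\begin{equation}\label{ric}
\left\{\begin{array}{ll}
A'=A^2-\dfrac nrA-1+\alpha,\qquad&\alpha'=\alpha\,(A-qB),\\[2mm]
B'=B^2-\dfrac nrB-1+\beta,&\beta'=\beta\,(B-pA),
\end{array}\right.
\end{equation}
and one differentiation gives
\begin{equation}\label{mon}
\left\{\begin{array}{l}
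A''+\Big(\dfrac nr-2A\Big)A'=\dfrac n{r^2}A+\alpha\,(A-qB),\\[2mm]
B''+\Big(\dfrac nr-2B\Big)B'=\dfrac n{r^2}B+\beta\,(B-pA).
\end{array}\right.
\end{equation}
By \eqref{ric}, $\alpha$ is a function of $(r,A,A')$ and $\beta$ is a function of $(r,B,B')$. Both are positive, so \eqref{mon} is a closed monotone system. We will see that $(A,B)$ is a front of this system, going from $(0,0)$ to $(\min(q,1),\min(p,1))$. This leads to our main result.

\begin{theo}[Uniqueness for the Hamiltonian system]\label{th:ham}
Under assumption (A), system \eqref{sys} has at most one positive solution, up to translation. This solution is radial and decreasing about some point.
\end{theo}

\begin{rem}
Under (A), a positive solution exists when $\frac1{p+1}+\frac1{q+1}>1-\frac2N$ (see \cite{BDR}). This condition is also necessary, a known fact which reappears in the proof of Lemma \ref{lem:poh}. Theorem \ref{th:ham} therefore completes the classification of positive solutions for $pq>1$.
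\end{rem}

\subsection{Main results for fourth order and nonlocal equations}

We next consider the Schr\"odinger equation with mixed dispersion
\begin{equation}\label{four}
\Delta^2u-c_1\Delta u+c_0u=u^p\qquad\mbox{in }\R^N.
\end{equation}

\paragraph{Assumption (B)} $N\ge1$, $p>1$, $c_0>0$ and $c_1\ge2\sqrt{c_0}$.

\medskip
Under (B), the operator is $(a-\Delta)(b-\Delta)$ with $0<a\le b$. This condition plays the role of the small mass condition of \cite{FGW}, and the factorization has been used for instance in \cite{AT,BCDN,BH}. Uniqueness was obtained in dimension one by Amick and Toland \cite{AT}, and in \cite{BCDN} for solutions of least energy when the fourth order term is a small perturbation.

\begin{theo}[Uniqueness for the fourth order equation]\label{th:four}
Under assumption (B), equation \eqref{four} has at most one positive solution, up to translation.
\end{theo}

Our last result concerns the Choquard equation
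\begin{equation}\label{cho}
-\Delta u+u=(I*u^p)\,u^{p-1}\quad\mbox{in }\R^N,\qquad I(x)=|x|^{\gamma-N}.
\end{equation}

\paragraph{Assumption (C)} $2\le\gamma<N$ and $p\ge2$.

\medskip
For $N=3$ and $\gamma=p=2$, uniqueness is due to Lieb \cite{Li} and to Ma and Zhao \cite{MZ}. Perturbative results for ground states are given in \cite{Xi,Se}, and the general question is discussed in \cite{MV}.

\begin{theo}[Uniqueness for the Choquard equation]\label{th:cho}
Under assumption (C), equation \eqref{cho} has at most one positive solution in $L^p(\R^N)$, up to translation.
\end{theo}

\begin{rem}
Our argument does not cover \eqref{cho} when $\gamma<2$ or $p<2$. We do not discuss the nondegeneracy of the solutions.
\end{rem}

In the whole paper, ``decreasing'' means strictly decreasing. For $c>0$, we denote by $G_c$ the kernel of $(c-\Delta)^{-1}$, and we write $G=G_1$. These kernels are positive, radial, decreasing and integrable.

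\subsection*{}\vspace{-2.2em}
\subsection{Organization of the paper}
Section \ref{sec:pre} introduces the order between radial functions and the sliding argument. In Section \ref{sec:shape}, we show that the functions $\alpha$ and $\beta$ of \eqref{unk} are monotone for every positive solution of \eqref{sys}. Theorem \ref{th:ham} is deduced in Section \ref{sec:uni}. Section \ref{sec:other} contains the proofs of Theorems \ref{th:four} and \ref{th:cho}.

\section{Preliminary results}\label{sec:pre}

The four subsections below collect the tools that are common to the three problems. We define the order and prove a strong maximum principle for it, we study the limit of a logarithmic derivative, we describe the sliding argument, and we recall the moving plane method.

\subsection{An order between radial functions}

\begin{defi}[Profiles and their order]
A \emph{profile} is a positive radial function of class $C^2(\R^N)$ which tends to $0$ at infinity. For a positive radial function $w$ of class $C^1$, we set $A_w=-w'/w$. Given two positive radial functions, we write $w_1\succeq w_2$ if $w_1/w_2$ is non-increasing in $r$. If they are of class $C^2$, we write $w_1\succ w_2$ if
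$$A_{w_1}>A_{w_2}\ \mbox{ on }(0,+\infty)\qquad\mbox{and}\qquad A_{w_1}'(0)>A_{w_2}'(0).$$
\end{defi}

In particular, $w\succ1$ means that $w'<0$ on $(0,+\infty)$ and $w''(0)<0$.

\begin{lem}[Comparison on the two sides of a zero]\label{lem:half}
Let $c>0$ and let $z\in C^2(\R^N)$ be radial, with a non-positive limit at infinity. Assume that there is $r_0\in[0,+\infty]$ such that $F=(c-\Delta)z$ satisfies
$$F>0\ \mbox{ on }[0,r_0),\qquad F<0\ \mbox{ on }(r_0,+\infty).$$
If $z(r_1)=0$ with $r_1>0$, then $z'(r_1)<0$. If $z(0)=0$, then $z''(0)<0$.
\end{lem}

\begin{proof}
If $0<r_1\le r_0$, the maximum principle gives $z>0$ in $\{|x|<r_1\}$. If $r_1>r_0$, it gives $z<0$ in $\{|x|>r_1\}$. In both cases, Hopf's lemma yields $z'(r_1)<0$.

Assume that $z(0)=0$. Then $r_0>0$, since otherwise the strong maximum principle would give $z<0$ in $\R^N$. Hence $Nz''(0)=-F(0)<0$.
\end{proof}

\begin{cor}[Strong maximum principle for the order]\label{cor:smp}
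Let $c>0$, let $w_1$ be a profile, and let $w_2$ be a profile or the constant $1$. Assume that $(c-\Delta)w_2>0$ and that the quotient
$$Q=\frac{(c-\Delta)w_1}{(c-\Delta)w_2}$$
satisfies $Q(r)>Q(r')$ whenever $r<r'$ and $Q(r')>0$. Then $w_1\succ w_2$.
\end{cor}

\begin{proof}
Fix $r_1\ge0$, and set $\mu=w_1(r_1)/w_2(r_1)>0$ and $z=w_1-\mu w_2$. The function $(c-\Delta)z$ has the sign of $Q-\mu$, so Lemma \ref{lem:half} applies. If $r_1>0$, we have $z'(r_1)=w_1(r_1)(A_{w_2}-A_{w_1})(r_1)$. If $r_1=0$, we have $z''(0)=w_1(0)(A_{w_2}'-A_{w_1}')(0)$. The result follows.
\end{proof}

\subsection{Behaviour at infinity}

\begin{lem}[Limit of the logarithmic derivative]\label{lem:lim}
Let $c>0$ and let $w\succ1$ be a profile such that $f=(c-\Delta)w>0$. As $r\to+\infty$, the following holds.
\begin{itemize}
\item[(a)] $\limsup A_w\le\sqrt c$.
\item[(b)] If $f/w\to0$, then $A_w\to\sqrt c$ and $A_w'\to0$.
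\item[(c)] If $c=1$, $f\in C^1$ and $A_f\to k>0$, then $A_w\to\min(k,1)$ and $A_w'\to0$.
\end{itemize}
\end{lem}

\begin{proof}
We write $A=A_w$ and $g=f/w$, so that
\begin{equation}\label{ricw}
A'=A^2-\frac nrA-c+g.
\end{equation}
If $A\ge\sqrt c+\delta$ at some large $r$, then $A'\ge\delta'A^2$ from there on, for some $\delta'>0$, and $A$ blows up. This proves (a). If $g\to0$ and $A\le\sqrt c-\delta$ at some large $r$, then $A'\le-\delta'$ from there on, which contradicts $A>0$. This proves (b).

For (c), let $\kappa=\min(k,1)$. At a critical point of $A$, we have
$$g=1-A^2+\frac nrA\qquad\mbox{and}\qquad A''=\frac n{r^2}A+g\,(A-A_f).$$
Fix a small $\delta>0$ and take $r$ large. If $A\le\kappa-\delta$ at such a point, then $g\ge\delta$ and $A''<0$. If $A\ge k+\delta$, then $A''>0$. Together with (a), this shows that for large $r$ the function $A$ has no local minimum below $\kappa-\delta$ and no local maximum above $\kappa+\delta$. Since $\delta$ is arbitrary, $A$ has a limit $A_\infty\in[0,1]$. Then
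$$\int_r^{r+1}g\to1-A_\infty^2\qquad\mbox{and}\qquad \frac{g'}g\to A_\infty-k.$$
Hence $g$ is bounded and $A_\infty\le k$. If $A_\infty<k$, then $g\to0$ and $A_\infty=1$. If $A_\infty=k$, then $g\to1-A_\infty^2$. In both cases $A_\infty=\kappa$, and $A'\to0$ by \eqref{ricw}.
\end{proof}

\subsection{Sliding by dilations}

\begin{pro}[Ordering two profiles]\label{pro:slide}
Let $u_1\succ1$ and $u_2\succ1$ be profiles such that $A_{u_1}$ and $A_{u_2}$ have the same finite positive limit at infinity. Assume that, for every $\lambda>1$,
\begin{equation}\label{imp}
u_1(\lambda\,\cdot)\succeq u_2\quad\Longrightarrow\quad u_1(\lambda\,\cdot)\succ u_2.
\end{equation}
Then $u_1\succeq u_2$.
\end{pro}

\begin{proof}
The function
$$\Phi(\lambda,r)=\frac{\lambda A_{u_1}(\lambda r)}{A_{u_2}(r)}$$
extends continuously to $[1,+\infty)\times[0,+\infty]$, with
$$\Phi(\lambda,0)=\lambda^2\frac{A_{u_1}'(0)}{A_{u_2}'(0)},\qquad\Phi(\lambda,+\infty)=\lambda.$$
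Thus $\phi(\lambda)=\min_{[0,+\infty]}\Phi(\lambda,\cdot)$ is continuous. Moreover, $\phi(\lambda)\ge1$ if and only if $u_1(\lambda\,\cdot)\succeq u_2$. Each $A_{u_i}(r)$ lies between two positive multiples of $\min(r,1)$, so $\phi(\lambda)>1$ for large $\lambda$. By \eqref{imp}, $\phi$ does not take the value $1$ on $(1,+\infty)$. Therefore $\phi>1$ on this interval, and $\phi(1)\ge1$.
\end{proof}

\subsection{Useful results on moving planes}

Given an open half-space $H$, we denote by $f^H$ the reflection of a function $f$ across $\partial H$. If $K$ is a positive radial decreasing kernel and $x\in H$, then
\begin{equation}\label{refl}
\big(K*f-(K*f)^H\big)(x)=\int_HK_H(x,y)\,(f-f^H)(y)\,dy,\qquad 0<K_H(x,y)<K(x-y).
\end{equation}
In particular, $K*f$ is radial and decreasing when $f$ is.

For a measurable set $\Omega$, let $|\Omega|_R$ be the measure of $\Omega\cap\{|x|<R\}$. We will use the following elementary fact.
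\begin{itemize}
\item[(S)] Let $g$ be bounded and tend to $0$ at infinity. Assume either that $K\in L^1$, or that $K\in L^1+L^\infty$ and $g\in L^1$. For every $\varepsilon>0$, there are $R,\delta>0$ such that $|\Omega|_R<\delta$ implies $\|K*(g\one_\Omega)\|_\infty<\varepsilon$.
\end{itemize}

\begin{lem}[Criterion for radial symmetry]\label{lem:mp}
Let $u$ be positive, continuous, and tend to $0$ at infinity. Set $\Omega_H=\{x\in H:\ u(x)>u^H(x)\}$. Assume that there are $R,\delta>0$ such that, for every half-space $H$:
\begin{itemize}
\item[i)] if $|\Omega_H|_R<\delta$, then $\Omega_H=\emptyset$;
\item[ii)] if $\Omega_H=\emptyset$, then either $u\equiv u^H$, or $u<u^H$ in $H$.
\end{itemize}
Then $u$ is radial and decreasing about some point.
\end{lem}

\begin{proof}
Fix a unit vector $e$ and let $H_t=\{x\cdot e>t\}$. By i), $\Omega_{H_t}$ is empty for $t\ge R$. Let $t_0$ be the smallest number such that it is empty for all $t\ge t_0$. This number is finite because $u$ is positive and tends to $0$ at infinity.

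If $u<u^{H_{t_0}}$ in $H_{t_0}$, then $|\Omega_{H_t}|_R\to0$ as $t\to t_0$, and i) contradicts the definition of $t_0$. Hence $u$ is symmetric about $\partial H_{t_0}$. It is not symmetric about a parallel hyperplane, since it would then be periodic. By ii), $u$ is decreasing in the direction $e$ in $H_{t_0}$. So $\partial H_{t_0}$ contains every maximum point of $u$, and the result follows because $e$ is arbitrary.
\end{proof}

\section{Shape of the solutions of the Hamiltonian system}\label{sec:shape}

In this section, we assume (A) and we fix a positive solution $(u,v)$ of \eqref{sys}. It is smooth, and it satisfies $u=G*v^q$ and $v=G*u^p$. Exchanging the two unknowns if necessary, we suppose that $p\ge q$, and we set $\kappa=\min(q,1)$. Then $p>1$ and $p\kappa>1$.

We first prove the symmetry of the solution, then two differential inequalities, and finally the monotonicity of $\alpha$ and $\beta$.

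\subsection{Symmetry and limits}

\begin{lem}[The solution is a front]\label{lem:front}
After a translation, $u$ and $v$ are profiles with $u\succ1$ and $v\succ1$. They decay exponentially, and
$$A\to\kappa,\qquad B\to1,\qquad A'\to0,\qquad B'\to0\qquad\mbox{as }r\to+\infty.$$
\end{lem}

\begin{proof}~
\paragraph{Step 1: Exponential decay.}
Fix $\theta\in(0,1)$ with $p\kappa\theta>1$, and let $M=2/(1-\theta^2)$. Choose $\varepsilon\in(0,1/2)$ such that $M^p\zeta^{p\kappa}<(1-\theta^2)\zeta$ for $0<\zeta\le2\varepsilon$. Choose then $R>0$ such that $u,v<\varepsilon$ for $|x|\ge R$. For $t\in[0,\varepsilon]$ and $|x|\ge R$, we set
$$\bar v=\varepsilon e^{-\theta(|x|-R)}+t,\qquad\bar u=M\bar v^\kappa.$$
We have $\Delta\bar v\le\theta^2\bar v$ and, since $\kappa\le1$, $\Delta\bar u\le\theta^2\bar u$. It follows that
\begin{equation}\label{sup}
(1-\Delta)\bar u>\bar v^q,\qquad(1-\Delta)\bar v>\bar u^p.
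\end{equation}
The inequalities $u\le\bar u$ and $v\le\bar v$ hold in $\{|x|\ge R\}$ for $t=\varepsilon$. They are strict on $\{|x|=R\}$ for every $t$. If the least $t$ for which they hold were positive, there would be a contact point in $\{|x|>R\}$, which \eqref{sup} forbids. So they hold for $t=0$. In particular,
\begin{equation}\label{dec}
u^p\le Ce^{-\nu|x|}\qquad\mbox{with }\nu=p\kappa\theta>1.
\end{equation}

\paragraph{Step 2: Symmetry.}
We apply Lemma \ref{lem:mp} to $u$. Condition ii) follows by using \eqref{refl} twice. To check i), let
$$\xi=\sup_H\Big(1-\frac{u^H}u\Big)_+,\qquad\eta=\sup_H\Big(1-\frac{v^H}v\Big)_+.$$
For $t>0$ and $0<k\le p$, we have $1-t^k\le p\,(1-t)_+$. Thus \eqref{refl} gives
\begin{equation}\label{xieta}
\xi\le p\,\eta,\qquad\eta\le p\,\xi\,\sup\frac{G*(u^p\one_{\Omega_H})}{v}.
\end{equation}
Let $\Gamma(x)=(1+|x|)^{-n/2}e^{-|x|}$. By the classical asymptotics of $G$, the function $G/\Gamma$ is bounded below by a positive constant and belongs to $L^1+L^\infty$. Since $\Gamma(x+y)\ge\Gamma(x)\Gamma(y)$, we get $v\ge c\,\Gamma$ for some $c>0$, and then
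$$\frac{G*(u^p\one_{\Omega_H})}{v}\le C\;\frac G\Gamma*\Big(\frac{u^p}\Gamma\one_{\Omega_H}\Big).$$
By \eqref{dec}, $u^p/\Gamma$ decays exponentially. Hence (S) and \eqref{xieta} give i).

After a translation, $u$ is radial and decreasing, and so is $v=G*u^p$. Corollary \ref{cor:smp} with $w_2=1$ gives $u\succ1$ and $v\succ1$.

\paragraph{Step 3: Limits.}
From \eqref{dec} and $v\ge c\,\Gamma$, we get $\beta\to0$. We apply Lemma \ref{lem:lim}~(b) to $v$, and then Lemma \ref{lem:lim}~(c) to $u$ with $k=q$.
\end{proof}

From now on the solution is centred at the origin. The functions $A$ and $B$ extend to smooth odd functions of $r$, with $A'(0)>0$ and $B'(0)>0$.

\subsection{Two differential inequalities}

\begin{lem}[Monotonicity of $A/r$ and $B/r$]\label{lem:T}
We have $A'\le A/r$ and $B'\le B/r$ on $(0,+\infty)$.
\end{lem}

\begin{proof}
Let $T_1=A'-A/r$, $T_2=B'-B/r$ and $Lw=w''+(\frac nr-2A)w'$. By \eqref{mon},
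\begin{equation}\label{LA}
LA=\frac n{r^2}A+\alpha\,(A-qB).
\end{equation}
Differentiating \eqref{LA}, and dividing it by $r$, we obtain respectively
\begin{align*}
L(A')&=\frac{2n}{r^2}T_1+2(A')^2+\alpha\,(A'-qB')+\alpha\,(A-qB)^2,\\
L\Big(\frac Ar\Big)&=-\frac2{r^2}T_1+2\frac{A^2}{r^2}+\frac\alpha r\,(A-qB).
\end{align*}
Therefore
\begin{equation}\label{LT}
LT_1=\frac{2N}{r^2}T_1+2\Big(A'+\frac Ar\Big)T_1+\alpha\,(T_1-qT_2)+\alpha\,(A-qB)^2.
\end{equation}

By Lemma \ref{lem:front}, the quotients $T_1/A$ and $T_2/B$ tend to $0$ at $r=0$ and at infinity. Suppose that
$$M=\sup_{r>0}\max\Big(\frac{T_1}A,\frac{T_2}B\Big)>0.$$
This supremum is reached at some $r_1>0$. We may assume that it is reached by $T_1/A$, since the two equations of \eqref{mon} have the same form. Then $T_1-MA$ has a zero maximum at $r_1$, so that $L(T_1-MA)\le0$ there. On the other hand, $T_1(r_1)>0$ and $A'(r_1)>0$. So \eqref{LA} and \eqref{LT} give, at $r_1$,
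$$L(T_1-MA)=\frac{N+1}{r^2}T_1+2\Big(A'+\frac Ar\Big)T_1+q\alpha\,(MB-T_2)+\alpha\,(A-qB)^2>0.$$
This is a contradiction.
\end{proof}

We now set
$$s=\frac1{p+1}+\frac1{q+1},\qquad\ell=\frac A{q+1}+\frac B{p+1}.$$
Since $(p+1)(q+1)\ge4\sqrt{pq}>4$, we have
\begin{equation}\label{s}
0<1-s=\frac{pq-1}{(p+1)(q+1)}\le\frac{pq-1}4.
\end{equation}

\begin{lem}[Pohozaev inequality]\label{lem:poh}
On $(0,+\infty)$, we have
\begin{equation}\label{poh}
\ell'>\frac{A^2}{q+1}+\frac{B^2}{p+1}-AB.
\end{equation}
\end{lem}

\begin{proof}
We define
$$E=u'v'-uv+\frac{u^{p+1}}{p+1}+\frac{v^{q+1}}{q+1},\qquad Y=uv\,\ell=-\frac{vu'}{q+1}-\frac{uv'}{p+1}.$$
From \eqref{sys},
\begin{equation}\label{EY}
E'=-\frac{2n}r\,u'v',\qquad Y'=E-(1+s)\,u'v'+(1-s)\,uv-\frac nrY.
\end{equation}
Let $m=2n/(1+s)\ge n$ and $P=r^m\big(E-\frac mrY\big)$. By \eqref{EY},
$$P'=m\,r^{m-1}uv\,h,\qquad\mbox{where }h=(N-m)\frac\ell r-(1-s).$$
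By Lemma \ref{lem:front}, $P\to0$ and $h\to s-1<0$ at infinity.

If $N=1$, then $m=0$ and $P\equiv0$. If $N\ge2$, then $m>0$ and $P(0)=0$, so $h$ is positive somewhere. This forces $N>m$, that is, $s>1-2/N$. By Lemma \ref{lem:T}, $h$ is then non-increasing. Thus $P$ first increases and then decreases, and $P\ge0$.

In all cases we obtain $E\ge\frac nrY$. The second identity of \eqref{EY} then gives
$$\ell'=\frac{Y'}{uv}+\ell\,(A+B)\ge1-s-(1+s)AB+\ell\,(A+B)=1-s+\frac{A^2}{q+1}+\frac{B^2}{p+1}-AB.\qedhere$$
\end{proof}

\subsection{Monotonicity of $\alpha$ and $\beta$}

By \eqref{ric}, the monotonicity of $\alpha$ and $\beta$ amounts to $1/q\le\rho\le p$, where $\rho=B/A$. This function is smooth, even and positive, and $\rho(+\infty)=1/\kappa$.

\begin{lem}[Extremal values of $\rho$]\label{lem:ext}
Assume that $\rho$ reaches its maximum (resp. its minimum) $\sigma$ at a point $r_1\in[0,+\infty)$. Then, at $r_1$, we have $B=\sigma A$, $B'=\sigma A'$,
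\begin{equation}\label{first}
\sigma\alpha=\beta+(\sigma-1)(1+\sigma A^2),
\end{equation}
and the quantity
$$Z=\sigma(q\sigma-1)\,\alpha+(\sigma-p)\,\beta+2\sigma(\sigma-1)A'$$
is non-positive (resp. non-negative).
\end{lem}

\begin{proof}
The function $D=\sigma A-B$ is non-negative (resp. non-positive) on $[0,+\infty)$, and $D(r_1)=D'(r_1)=0$. By \eqref{ric} and \eqref{mon},
\begin{align*}
D'+\frac nrD&=\sigma A^2-B^2+\sigma\alpha-\beta-(\sigma-1),\\
D''+\frac nrD'-\frac n{r^2}D&=2\sigma AA'-2BB'+\sigma\alpha\,(A-qB)-\beta\,(B-pA).
\end{align*}
If $r_1>0$, these identities give \eqref{first} and $D''=-AZ$ at $r_1$, and the sign of $Z$ follows.

If $r_1=0$, then $D=dr^3+O(r^5)$ with $d\ge0$ (resp. $d\le0$). The first identity gives \eqref{first} as $r\to0$. The second one, divided by $r$, gives $(6+2n)\,d=-A'(0)Z$.
\end{proof}

\begin{pro}[Monotonicity of the two quotients]\label{pro:mono}
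The function $\beta=u^p/v$ is decreasing, and the function $\alpha=v^q/u$ is non-increasing.
\end{pro}

\begin{proof}~
\paragraph{Step 1: $\rho$ does not reach a maximum $\sigma$ with $\sigma>1$ and $\sigma\ge p$.}
Suppose that it does, at a point $r_1$. We claim that
\begin{equation}\label{low}
A'>-2(1-s)A^2\qquad\mbox{at }r_1.
\end{equation}
This is clear if $r_1=0$. If $r_1>0$, inequality \eqref{poh} reads
$$\Big(\frac1{q+1}+\frac\sigma{p+1}\Big)A'>\Big(s-1+\frac{(\sigma-1)(\sigma-p)}{p+1}\Big)A^2\ge-(1-s)A^2.$$
The coefficient of $A'$ is larger than $1/2$ because $2\sigma>p+1$, and \eqref{low} follows.

By \eqref{first}, we also have $\alpha>(\sigma-1)A^2$. Using \eqref{low} and \eqref{s}, we get
$$Z>\sigma(\sigma-1)\big(q\sigma-1-4(1-s)\big)A^2\ge0,$$
which contradicts Lemma \ref{lem:ext}.

This step uses only \eqref{s}, \eqref{poh} and Lemma \ref{lem:ext}, and not the convention $p\ge q$. So we may exchange the two unknowns: $1/\rho$ does not reach a maximum $\sigma'$ with $\sigma'>1$ and $\sigma'\ge q$.

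\paragraph{Step 2: $\beta$ is decreasing.}
We have $\rho(+\infty)=1/\kappa<p$. If $\rho\ge p$ somewhere, then $\rho$ reaches a maximum $\sigma\ge p>1$, which Step 1 excludes. Hence $B<pA$ and $\beta'<0$ on $(0,+\infty)$.

\paragraph{Step 3: $\alpha$ is non-increasing.}
Suppose that $\rho<1/q$ somewhere. Since $\rho(+\infty)\ge1/q$, the function $\rho$ reaches its minimum $\sigma<1/q$ at some point $r_1$. The end of Step 1 excludes $\sigma<1$. Thus $1\le\sigma<1/q<p$.

Let $k=(p-\sigma)/(2\sigma)>0$. From $A\le B/\sigma$, we get $\beta'\ge-2kB\beta$ everywhere. By \eqref{mon} and Lemma \ref{lem:T},
$$B''-2BB'=\frac nr\Big(\frac Br-B'\Big)+\beta'\ge-2kB\beta.$$
We multiply by $v^2$, and we use Step 2 and $(v^2)'=-2Bv^2\le0$. This gives, for $r>r_1$,
$$(v^2B')'\ge k\beta\,(v^2)'\ge k\beta(r_1)\,(v^2)'.$$
Integrating over $(r_1,+\infty)$, we obtain $B'\le k\beta$ at $r_1$. Since $\sigma A'=B'$ at this point, we deduce that
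$$Z<(\sigma-p)\,\beta+2(\sigma-1)k\beta=-\frac{p-\sigma}\sigma\,\beta<0.$$
This contradicts Lemma \ref{lem:ext}. Hence $A\le qB$ and $\alpha'\le0$.
\end{proof}

\section{Uniqueness for the Hamiltonian system}\label{sec:uni}

Proposition \ref{pro:mono} is the property which allows us to slide.

\begin{proof}[Proof of Theorem \ref{th:ham}]
We may assume that $p\ge q$. Let $(u_1,v_1)$ and $(u_2,v_2)$ be two positive solutions, both centred at the origin as in Lemma \ref{lem:front}. Let $\alpha_2$ and $\beta_2$ be the quotients \eqref{unk} of the second one.

\paragraph{Step 1: Proof of \eqref{imp}.}
Let $\lambda>1$, $U=u_1(\lambda\,\cdot)$ and $V=v_1(\lambda\,\cdot)$. Then
$$(\lambda^2-\Delta)U=\lambda^2V^q,\qquad(\lambda^2-\Delta)V=\lambda^2U^p.$$
Assume that $U\succeq u_2$. The quotient
$$\frac{(\lambda^2-\Delta)V}{(\lambda^2-\Delta)v_2}=\lambda^2\Big(\frac U{u_2}\Big)^p\,\frac{\beta_2}{\beta_2+\lambda^2-1}$$
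is positive, and it is decreasing because $\beta_2$ is. By Corollary \ref{cor:smp}, $V\succ v_2$. Since $\alpha_2$ is non-increasing, the quotient
$$\frac{(\lambda^2-\Delta)U}{(\lambda^2-\Delta)u_2}=\lambda^2\Big(\frac V{v_2}\Big)^q\,\frac{\alpha_2}{\alpha_2+\lambda^2-1}$$
is in turn positive and decreasing. By Corollary \ref{cor:smp} again, $U\succ u_2$.

\paragraph{Step 2: Conclusion.}
Both $A_{u_1}$ and $A_{u_2}$ tend to $\kappa$, so Proposition \ref{pro:slide} gives $u_1\succeq u_2$. Exchanging the two solutions, we get $u_1=\mu u_2$ for some $\mu>0$. Then $v_1=G*u_1^p=\mu^pv_2$ and $u_1=G*v_1^q=\mu^{pq}u_2$. As $pq>1$, we conclude that $\mu=1$.
\end{proof}

\begin{rem}
For the scalar equation $-\Delta u+u=u^p$, the quotient $u^{p-1}$ is decreasing as soon as $u$ is. Section \ref{sec:pre} and the argument above then give a short proof of Kwong's theorem \cite{Kw}.
\end{rem}

\section{Uniqueness for the fourth order and Choquard equations}\label{sec:other}

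For each of the two equations, we check the assumptions of Proposition \ref{pro:slide}.

\subsection{The fourth order equation}

We write \eqref{four} as $(a-\Delta)(b-\Delta)u=u^p$ with $0<a\le b$. A positive solution satisfies $u=G_a*G_b*u^p$. We introduce the auxiliary unknowns
$$v=(b-\Delta)u=G_a*u^p,\qquad w=(a-\Delta)u=G_b*u^p.$$

\begin{lem}[Shape of the solution]\label{lem:four}
Let $u$ be a positive solution of \eqref{four}. After a translation, $u$, $v$ and $w$ are profiles, $u\succ1$, the quotient $v/u$ is decreasing, and $A_u\to\sqrt a$ at infinity.
\end{lem}

\begin{proof}
Let $\xi=\sup_H(u-u^H)_+$. Using \eqref{refl} twice, we get condition ii) of Lemma \ref{lem:mp}, and also
$$\xi\le p\,\xi\,\|G_a*G_b*(u^{p-1}\one_{\Omega_H})\|_\infty.$$
With (S), this gives condition i). So $u$, $v$ and $w$ are decreasing profiles after a translation, and $u\succ1$ by Corollary \ref{cor:smp}.

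For $\mu>0$, the function $z=w-\mu u$ satisfies
\begin{equation}\label{z}
(b+\mu-\Delta)z=u\,\big(u^{p-1}-\mu(b-a+\mu)\big).
\end{equation}
Given $r_1>0$, we choose $\mu=w(r_1)/u(r_1)$. Lemma \ref{lem:half} then gives $(w/u)'(r_1)<0$. Thus $w/u$ and $v/u=w/u+b-a$ are decreasing.

Suppose that $w/u$ has a positive limit $2\mu$. For this $\mu$, we have $z\ge\mu u$, and the right-hand side of \eqref{z} is negative for large $r$. The maximum principle gives $\mu u\le z\le Ce^{-r\sqrt{b+\mu}}$. This contradicts Lemma \ref{lem:lim}~(a) with $c=a$. Hence $w/u\to0$, and Lemma \ref{lem:lim}~(b) gives $A_u\to\sqrt a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:four}]
Let $u_1$ and $u_2$ be two positive solutions centred at the origin, and let $v_i=(b-\Delta)u_i$. For $\lambda>1$, the function $U=u_1(\lambda\,\cdot)$ solves
$$(\lambda^2a-\Delta)(\lambda^2b-\Delta)U=\lambda^4U^p.$$
We choose its auxiliary unknown so that it satisfies an equation with the same operator as $v_2$. Namely, we set
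$$c=\lambda^2(a+b)-a>b,\qquad V=(c-\Delta)U=\lambda^2v_1(\lambda\,\cdot)+(\lambda^2-1)a\,U.$$
Then $V$ is a profile, and
$$(a-\Delta)V=\lambda^4U^p-d\,U,\qquad d=(\lambda^2a-a)(\lambda^2b-a)>0.$$

Assume that $U\succeq u_2$. In the quotient
$$\frac{(a-\Delta)V}{(a-\Delta)v_2}=\Big(\frac U{u_2}\Big)^p\big(\lambda^4-d\,U^{1-p}\big),$$
the first factor is positive and non-increasing, and the second one is decreasing. So Corollary \ref{cor:smp} gives $V\succ v_2$. By Lemma \ref{lem:four}, the quotient
$$\frac{(c-\Delta)U}{(c-\Delta)u_2}=\frac V{v_2}\cdot\frac1{1+(c-b)\,u_2/v_2}$$
is then positive and decreasing, and we get $U\succ u_2$.

This proves \eqref{imp}. Applying Proposition \ref{pro:slide} in both directions, we obtain $u_1=\mu u_2$ for some $\mu>0$, and the equation gives $\mu=1$.
\end{proof}

\subsection{The Choquard equation}

We first show that the Riesz potential preserves our order. This is the only place where $\gamma\ge2$ is needed.

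\begin{lem}[Monotonicity of the Riesz potential]\label{lem:riesz}
Let $2\le\gamma<N$. Let $f_1$ and $f_2$ be positive continuous radial functions with exponential decay. If $f_1\succeq f_2$, then $I*f_1\succeq I*f_2$.
\end{lem}

\begin{proof}
We use Rubin's representation \cite{Ru} of the Riesz potential of a radial function. For $0<\gamma<N$, there is a constant $C=C(N,\gamma)>0$ such that
\begin{equation}\label{rubin}
(I*f)(\sqrt\tau)=C\,\tau^{1-N/2}\int_0^\infty k(\tau-t)\,t^{\frac{N-\gamma}2-1}\int_0^\infty k(t'-t)\,f(\sqrt{t'})\,dt'\,dt,
\end{equation}
where $k(t)=t^{\gamma/2-1}$ for $t>0$ and $k(t)=0$ for $t\le0$.

For $\gamma\ge2$, the function $k$ is log-concave. Hence each of the kernels $K(x,y)=k(x-y)$ and $K(x,y)=k(y-x)$ satisfies
$$\mathcal D:=K(x,y)K(x',y')-K(x,y')K(x',y)\ge0\qquad\mbox{for }x<x',\ y<y'.$$
If $g_1/g_2$ is non-increasing and $x<x'$, the associated integral operator satisfies
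$$Kg_1(x)\,Kg_2(x')-Kg_1(x')\,Kg_2(x)=\iint_{y<y'}\mathcal D\,\big(g_1(y)g_2(y')-g_1(y')g_2(y)\big)\,dy\,dy'\ge0.$$
So $Kg_1/Kg_2$ is non-increasing. Multiplication by a positive weight does not change a quotient, and the result follows from \eqref{rubin}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cho}]~
\paragraph{Step 1: Shape of a solution.}
Let $u\in L^p$ be a positive solution. The potential $W=I*u^p$ is continuous and tends to $0$ at infinity, and $u=G*(Wu^{p-1})$. Since $Wu^{p-2}\to0$, the maximum principle shows that $u$ decays exponentially.

Condition ii) of Lemma \ref{lem:mp} follows from \eqref{refl}. Let $\xi=\sup_H(u-u^H)_+$. In $H$, we have
\begin{align*}
W-W^H&\le p\,\xi\;I*(u^{p-1}\one_{\Omega_H}),\\
Wu^{p-1}-(Wu^{p-1})^H&\le(p-1)\,\xi\,Wu^{p-2}\one_{\Omega_H}+u^{p-1}(W-W^H)_+.
\end{align*}
By \eqref{refl}, we deduce that
$$\xi\le C\xi\,\Big(\|G*(Wu^{p-2}\one_{\Omega_H})\|_\infty+\|I*(u^{p-1}\one_{\Omega_H})\|_\infty\Big),$$
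and (S) gives condition i). After a translation, $u$ and $W$ are therefore radial and decreasing. So is $g=Wu^{p-2}$, because $p\ge2$. Corollary \ref{cor:smp} gives $u\succ1$, and Lemma \ref{lem:lim}~(b) gives $A_u\to1$.

\paragraph{Step 2: Sliding.}
Let $u_1$ and $u_2$ be two such solutions centred at the origin, and let $g_2=(I*u_2^p)u_2^{p-2}$. Let $\lambda>1$, and assume that $U=u_1(\lambda\,\cdot)\succeq u_2$. We have
$$\frac{(\lambda^2-\Delta)U}{(\lambda^2-\Delta)u_2}=\lambda^{2+\gamma}\,\frac{I*U^p}{I*u_2^p}\,\Big(\frac U{u_2}\Big)^{p-1}\frac{g_2}{g_2+\lambda^2-1}.$$
By Lemma \ref{lem:riesz} and Step 1, this quotient is positive and decreasing. Hence $U\succ u_2$, which is \eqref{imp}. Proposition \ref{pro:slide}, applied in both directions, gives $u_1=\mu u_2$ for some $\mu>0$. The equation then gives $\mu^{2p-2}=1$, so that $u_1=u_2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} C. J. Amick, J. F. Toland, \emph{Homoclinic orbits in the dynamic phase-space analogy of an elastic strut}, European J. Appl. Math. 3 (1992), 97--114.

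\bibitem{BN} H. Berestycki, L. Nirenberg, \emph{On the method of moving planes and the sliding method}, Bol. Soc. Brasil. Mat. 22 (1991), 1--37.

\bibitem{BCDN} D. Bonheure, J.-B. Casteras, E. Moreira dos Santos, R. Nascimento, \emph{Orbitally stable standing waves of a mixed dispersion nonlinear Schr\"odinger equation}, SIAM J. Math. Anal. 50 (2018), 5027--5071.

\bibitem{BH} D. Bonheure, F. Hamel, \emph{One-dimensional symmetry and Liouville type results for the fourth order Allen-Cahn equation in $\R^N$}, arXiv:1508.00333.

\bibitem{BDR} D. Bonheure, E. Moreira dos Santos, M. Ramos, \emph{Ground state and non-ground state solutions of some strongly coupled elliptic systems}, Trans. Amer. Math. Soc. 364 (2012), 447--491.

\bibitem{BDT} D. Bonheure, E. Moreira dos Santos, H. Tavares, \emph{Hamiltonian elliptic systems: a guide to variational frameworks}, Port. Math. 71 (2014), 301--395.

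\bibitem{BS} J. Busca, B. Sirakov, \emph{Symmetry results for semilinear elliptic systems in the whole space}, J. Differential Equations 163 (2000), 41--56.

\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi, T.-P. Tsai, \emph{Spectra of linearized operators for NLS solitary waves}, SIAM J. Math. Anal. 39 (2007), 1070--1111.

\bibitem{CLO} W. Chen, C. Li, B. Ou, \emph{Classification of solutions for an integral equation}, Comm. Pure Appl. Math. 59 (2006), 330--343.

\bibitem{Co} C. V. Coffman, \emph{Uniqueness of the ground state solution for $\Delta u-u+u^3=0$ and a variational characterization of other solutions}, Arch. Rational Mech. Anal. 46 (1972), 81--95.

\bibitem{Da} R. Dalmasso, \emph{Existence and uniqueness of positive solutions of semilinear elliptic systems}, Nonlinear Anal. 39 (2000), 559--568.

\bibitem{FY} D. G. de Figueiredo, J. Yang, \emph{Decay, symmetry and existence of solutions of semilinear elliptic systems}, Nonlinear Anal. 33 (1998), 211--234.

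\bibitem{FGW} N. Forcadel, A. Ghorbel, S. Walha, \emph{Existence and uniqueness of traveling wave for accelerated Frenkel-Kontorova model}, J. Dynam. Differential Equations 26 (2014), 1133--1169.

\bibitem{FL} R. L. Frank, E. Lenzmann, \emph{Uniqueness of non-linear ground states for fractional Laplacians in $\R$}, Acta Math. 210 (2013), 261--318.

\bibitem{HV} J. Hulshof, R. van der Vorst, \emph{Asymptotic behaviour of ground states}, Proc. Amer. Math. Soc. 124 (1996), 2423--2431.

\bibitem{KT} Y. Kabeya, K. Tanaka, \emph{Uniqueness of positive radial solutions of semilinear elliptic equations in $\R^N$ and S\'er\'e's non-degeneracy condition}, Comm. Partial Differential Equations 24 (1999), 563--598.

\bibitem{Ka} S. Karlin, \emph{Total Positivity}, Vol. I, Stanford University Press, 1968.

\bibitem{Kw} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. 105 (1989), 243--266.

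\bibitem{Li} E. H. Lieb, \emph{Existence and uniqueness of the minimizing solution of Choquard's nonlinear equation}, Stud. Appl. Math. 57 (1977), 93--105.

\bibitem{MZ} L. Ma, L. Zhao, \emph{Classification of positive solitary solutions of the nonlinear Choquard equation}, Arch. Ration. Mech. Anal. 195 (2010), 455--467.

\bibitem{MS} K. McLeod, J. Serrin, \emph{Uniqueness of positive radial solutions of $\Delta u+f(u)=0$ in $\R^n$}, Arch. Rational Mech. Anal. 99 (1987), 115--145.

\bibitem{Mi} E. Mitidieri, \emph{A Rellich type identity and applications}, Comm. Partial Differential Equations 18 (1993), 125--151.

\bibitem{MV} V. Moroz, J. Van Schaftingen, \emph{A guide to the Choquard equation}, J. Fixed Point Theory Appl. 19 (2017), 773--813.

\bibitem{RT} M. Ramos, H. Tavares, \emph{Solutions with multiple spike patterns for an elliptic system}, Calc. Var. Partial Differential Equations 31 (2008), 1--25.

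\bibitem{Ru} B. S. Rubin, \emph{One-dimensional representation, inversion, and certain properties of the Riesz potentials of radial functions}, Math. Notes 34 (1983), 751--757.

\bibitem{Se} J. Seok, \emph{Limit profiles and uniqueness of ground states to the nonlinear Choquard equations}, Adv. Nonlinear Anal. 8 (2019), 1083--1098.

\bibitem{SW} N. Shioji, K. Watanabe, \emph{A generalized Poho\v zaev identity and uniqueness of positive radial solutions of $\Delta u+g(r)u+h(r)u^p=0$}, J. Differential Equations 255 (2013), 4448--4475.

\bibitem{Si} B. Sirakov, \emph{On the existence of solutions of Hamiltonian elliptic systems in $\R^N$}, Adv. Differential Equations 5 (2000), 1445--1464.

\bibitem{Xi} C.-L. Xiang, \emph{Uniqueness and nondegeneracy of ground states for Choquard equations in three dimensions}, Calc. Var. Partial Differential Equations 55 (2016), Art. 134.

\end{thebibliography}

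\end{document}
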